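# High-dimensional chaos for a stochastic two-layer quasi-geostrophic model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lyapunov spectrum of the two-layer quasi-geostrophic model on the β-plane is studied, with additive noise on the upper layer alone. The untruncated model is shown to have arbitrarily many positive Lyapunov exponents. Consider a power-law forcing of intensity $\eta$ with a sufficiently weak zonal part, viscosity $\nu$ and large $\beta$. Then every ergodic invariant measure has at least $c(\eta/\nu^3)^{\kappa}$ positive exponents, for some $\kappa>0$. If the zonal part is weaker still, the $d$-th exponent is at least $c_d\eta^{1/3}$, independently of the viscosity. The proof rests on an infinite family of isolated resonant Rossby triads and on a general criterion for transferring several Lyapunov exponents from averaged subsystems to an SPDE. The result also holds for the Navier–Stokes equations on the β-plane.

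**Keywords:** Lyapunov exponents; SPDEs; resonant averaging; stochastic geophysical flow models.

**AMS Subject Classification:** *Primary:* 37H15, 76U60. *Secondary:* 60H15, 37L30, 86A08.

## 1 Introduction

In this work we ask how many independent instabilities a wind-driven ocean model sustains in statistical equilibrium. The model is the two-layer quasi-geostrophic (2LQG) system, with a white-in-time forcing on the top layer. We show that the number of unstable directions grows without bound with the strength of the forcing, provided the β-effect is strong.

In mathematical terms, the question concerns the Lyapunov exponents $\lambda_1\ge\lambda_2\ge\dots$ of the equation linearised along a stationary solution. Positivity of $\lambda_1$ is the usual definition of chaos. Turbulence is expected to be much more than that: the number of positive exponents should diverge with the Reynolds number. This expectation goes back to Kolmogorov's questions on attractors (see [1]) and to Ruelle [23]. Upper bounds on this number are classical [12, 23]. The classical lower bounds, such as [20], count the unstable directions of a steady state and say nothing about typical trajectories.

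Earlier work on the stochastic 2LQG model concerns the strongly damped regime. There Chueshov, Duan and Schmalfuss [11] showed that the top layer determines the long time dynamics. Carigi, Bröcker and Kuna [9] proved exponential ergodicity when the bottom friction is large compared with the forcing, and used it to establish linear response [10]. We consider the opposite regime. Our result holds for every ergodic invariant measure, so uniqueness is not needed.

Lower bounds on Lyapunov exponents are hard to obtain even with noise. Bedrossian, Blumenthal and Punshon-Smith [4] introduced a Fisher information method, which gives $\lambda_1>0$ for Galerkin truncations of the Navier–Stokes equations [5]. Transverse exponents of such truncations are treated in [15]. For the untruncated equations, $\lambda_1>-\infty$ is proved in [14], and a Furstenberg–Khasminskii formula in [19, 21]. All these results concern the top exponent.

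Our starting point is resonant averaging as $\beta\to\infty$, developed for one layer by Kuksin and Maiocchi [17]. We show that the averaged system contains infinitely many closed finite dimensional subsystems, each chaotic when forced strongly enough. The main difficulty is the return to finite $\beta$. Lyapunov exponents are not lower semicontinuous, and a coupling of size $1/\beta$ could in principle turn growing perturbations into strongly damped ones. We exclude this by showing that the noise randomises the coupling at exactly the size $1/\beta$, simultaneously for all vectors of a $d$-dimensional space. The idea that polynomially small noise prevents such alignment over logarithmic times appears, in finite dimensions, in [6, 15].

**Overview of the results.** The model, presented in Section 2, is
$$
\begin{aligned}
dq_1+J(\psi_1,q_1+\beta y)\,dt&=(\nu\Delta^2\psi_1+f)\,dt+dW,\\
\partial_tq_2+J(\psi_2,q_2+\beta y)&=\nu\Delta^2\psi_2-r\Delta\psi_2,
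\end{aligned}\tag{1.1}
$$
with $q_1=\Delta\psi_1+F_1(\psi_2-\psi_1)$ and $q_2=\Delta\psi_2+F_2(\psi_1-\psi_2)$. The noise has variance comparable to $\eta|k|^{-\alpha}$ on wavevectors with $k_x\neq0$, and to $\eta_z|k|^{-\alpha}$ on the *zonal* wavevectors, those with $k_x=0$.

**Theorem 4.1** (see Section 4 for the precise statement). *Let $\alpha$ be large and let $F_1+F_2$ lie outside a countable set. If $\eta\ge C\eta_z$ and $d\le c(\eta/\nu^3)^{1/(4\alpha+24)}$, then for all large $\beta$ every ergodic invariant measure satisfies*
$$\lambda_d\ge c\min\big\{d^{-4\alpha/3}\eta^{1/3},\ \nu(\eta/\eta_z)^{1/2}\big\}>0 .$$

Since $\eta$ measures the injection of enstrophy, $\eta^{1/3}$ is the rate suggested by dimensional analysis of two-dimensional turbulence. Section 3 treats the averaged subsystems and proves a general criterion, Assumption B, for a lower bound on $\lambda_d$. Section 4 verifies it for (1.1).

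## 2 The stochastic 2LQG model

### 2.1 Mathematical setup and notation

We work with periodic functions of zero mean on $[0,2\pi]^2$. Here $J(a,b)=a_xb_y-a_yb_x$, $\nu,F_1,F_2>0$ and $r\ge0$. Put $F=F_1+F_2$, $h_1=F_2/F$ and $h_2=F_1/F$. The scalar product $\langle q,q'\rangle$ is the spatial average of $h_1q_1q_1'+h_2q_2q_2'$, extended bilinearly to complex fields. The norm of $H^j$ is $\|q\|_j=\|(-\Delta)^{j/2}q\|_0$.

The streamfunction is $\psi=-Gq$, where $G$ is the Fourier multiplier
$$G(k)=\frac1{|k|^2(|k|^2+F)}\begin{pmatrix}|k|^2+F_2&F_1\\F_2&|k|^2+F_1\end{pmatrix}.\tag{2.1}$$
Set $Rq=-\partial_x\psi$, $Dq=\nu\Delta^2\psi-(0,r\Delta\psi_2)$ and $S(q,q')_i=-J(\psi_i,q_i')-J(\psi_i',q_i)$. Then (1.1) reads
$$dq=\big(\beta Rq+Dq+\tfrac12S(q,q)+(f,0)\big)dt+(dW,0).\tag{2.2}$$
On every $H^j$, the operator $R$ is skew-adjoint and $D-\nu\Delta$ is bounded.

The *mode* $(k,b)$ is $e^{ik\cdot x}v_b$, where $v_0=(1,1)$ is barotropic and $v_1=(\sqrt{h_2/h_1},-\sqrt{h_1/h_2})$ is baroclinic. The modes form an orthonormal basis. On the mode $(k,b)$, the operators $G^{-1}$ and $R$ have eigenvalues
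$$\kappa_{k,b}=|k|^2+bF\qquad\text{and}\qquad i\omega_{k,b}=ik_x/\kappa_{k,b}.$$
Applied to the modes $(p,b)$ and $(l,b')$, the form $S$ has component
$$(p\times l)\big(\kappa_{l,b'}^{-1}-\kappa_{p,b}^{-1}\big)\gamma_{bb'b''}\tag{2.3}$$
on $(p+l,b'')$. Here $\gamma_{bb'b''}=\sum_ih_iv_{b,i}v_{b',i}v_{b'',i}$, so that $\gamma_{bb'0}=\delta_{bb'}$.

Let $\mathfrak F$ be the set of $F>0$ for which $\omega_{p+l,0}=\omega_{p,1}+\omega_{l,b}$ for some $p,l,b$ with $p$ and $p+l$ non-zonal. Each such equation has finitely many roots, so $\mathfrak F$ is a countable set of algebraic numbers. **We assume $F\notin\mathfrak F$.**

### 2.2 The stochastic forcing

Let $\delta>0$ be a small absolute constant, fixed in the proof of B1. Let $s$ be an integer with $\delta(s-4)\ge4$, and let $\alpha>2s+22$. We take $W=\sum_k\sqrt{\sigma_k}B_k(t)e^{ik\cdot x}$, where $\sigma_k=\sigma_{-k}$ and the $B_k$ are standard complex Brownian motions, independent apart from $B_{-k}=\bar B_k$. We assume that $f\in H^{s+10}$ and that, for some $\eta,\eta_z>0$,
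$$
\begin{aligned}
&\eta\le|k|^\alpha\sigma_k\le C_\sigma\eta&&\text{if }k_x\ne0,\\
&\eta_z\le|k|^\alpha\sigma_k\le C_\sigma\eta_z,\quad|k|^\alpha|f_k|^2\le\nu\eta_z&&\text{if }k_x=0 .
\end{aligned}\tag{2.4}
$$
A *direction* is a deterministic function $g(t,x)$ with $\|g\|_{CM}^2=\int\sum_k|g_k|^2\sigma_k^{-1}dt<\infty$. We write $W+g$ for the path $W+\int_0^\cdot g\,dt$.

### 2.3 Solutions and Lyapunov exponents

Equation (2.2) is pathwise well posed in $H^{-1}$ and has invariant measures (see [9]). For each $\beta$ fix an ergodic one, $\mu$, and let $q$ be the stationary solution. On a given time interval, let $U$ be the sum of $1$, $\sup\|q\|_{s+10}$, and the $\frac13$-Hölder constant of $e^{-\beta Rt}q$ in $H^{s+8}$ over time lags at most one.

**Lemma 2.1.** *On an interval of unit length, every moment of $U$ is bounded independently of $\beta$ and $\mu$.*

*Proof.* The term $\beta R$ drops out of Itô's formula for the energy $\langle Gq,q\rangle$ and for every $\|q\|_j^2$. The energy is conserved by $S$ and dissipated by $D$, which bounds all moments of $\|q\|_{-1}$. Since $\langle S(q,q),q\rangle=0$ and $\|q\|_0^2\le\|q\|_1\|q\|_{-1}$, all moments of $\|q\|_0$ follow. Higher norms are then estimated as for the Navier–Stokes equations [18, Chapter 2]. The Hölder bound follows from (2.2) and Kolmogorov's criterion. ∎

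Let $J_{t,t'}$ be the solution operator of the linearised equation $\xi'=L\xi$, where $L=\beta R+D+S(q,\cdot)$. For $-s-6\le j\le s+10$ one has $\|S(q,\xi)\|_{j-1}\le C\|q\|_{s+10}\|\xi\|_j$. Energy estimates then give, for $j\le j'$ in this range and uniformly in $\beta$,
$$\|J_{t,t+\tau}\xi\|_{j'}\le C\big(1+\tau^{-(j'-j)/2}\big)e^{C\tau U^2}\|\xi\|_j.\tag{2.5}$$
The derivatives $u$ and $\dot\xi$ of $q$ and $\xi$ in a direction $g$ solve
$$u'=Lu+(g,0),\qquad\dot\xi'=L\dot\xi+S(u,\xi).\tag{2.6}$$
By the same estimates, second derivatives of $J_{t,t+\tau}$ on $H^{-s}$ are bounded by $Ce^{C\tau U^2}$ times the product of the two quantities $\sup\|u\|_{s+10}$.

The multiplicative ergodic theorem [22] defines the Lyapunov exponents through
$$\lambda_1+\dots+\lambda_d=\lim_{t\to\infty}t^{-1}\log\|\wedge^dJ_{0,t}\|.$$
By (2.5) they are the same in $H^{-1}$ and in $\mathcal H:=H^{-s}$. We work in $\mathcal H$ and write $\|\cdot\|$ for its norm.

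### 2.4 Resonant triads

Identify $\mathbb Z^2$ with $\mathbb Z[i]$, so that $\omega_{k,0}=\operatorname{Re}(1/k)$. Call a decomposition $k=p+l$ with $p,l\neq0$ *resonant* if $\omega_{k,0}=\omega_{p,0}+\omega_{l,0}$. A known example (see [7, 16] for the classification) is $k_3=k_1+k_2$, with
$$k_1=1+11i,\qquad k_2=8-34i,\qquad k_3=9-23i.$$

**Lemma 2.2.** *Let $n>23$ be a prime with $n\equiv3\pmod4$. Each $k=nk_j$ has exactly two resonant decompositions: $k=\bar k+(k-\bar k)$, and the one coming from $k_3=k_1+k_2$.*

*Proof.* Put $z=|k|^2k-2k_xpl$. The resonance condition $\operatorname{Re}(k/(pl))=k_x/|k|^2$ is equivalent to $|z|=|k|^3$. As $n$ is a Gaussian prime, this forces $n^3\mid z$. Hence $n\mid pl$, and $n$ divides both $p$ and $l$. It therefore suffices to treat $k=k_j$.

With $\varpi=6+5i$ and $\varrho=2+i$ we have
$$k_1=(1+i)\varpi,\qquad k_2=-2i\bar\varrho\varpi,\qquad k_3=-(1+i)\varrho\varpi.$$
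If an odd prime factor $\pi$ of $k$ divides $z$, then it divides $p$ and $l$, so $\pi^2\mid z$. Thus
$$z=u|k|^2k\prod_\pi(\pi/\bar\pi)^{a_\pi},\qquad u^4=1,\quad a_\pi\in\{1,0,-2\}.$$
Each choice determines $(p-l)^2=k^2-4pl$, which must be a square. We list the possible values.

- For $k_1$ there are twelve. Eight are $k_1^2$ times
$$1,\ -3,\ -3+44i,\ 1+44i,\ 21+20i,\ 21+24i,\ -23+20i,\ -23+24i,$$
and four are $(1+i)^2$ times
$$-33+544i,\ -2629-180i,\ -1693+1480i,\ -969-1116i.$$
- For $k_2$, integrality of $pl$ leaves $u=\pm1$. Then $(p-l)^2/4$ has odd real part, so its imaginary part must be divisible by $4$, which fixes $u$. The nine values of $(p-l)^2/4$ are
$$\begin{gathered}-273-136i,\ -11-60i,\ -2585+408i,\ 819+408i,\ 825+4500i,\\ -1755-60i,\ -3543+2324i,\ -2373+4664i,\ 1435+3768i.\end{gathered}$$
- For $k_3$, note that $\varrho/\bar\varrho\equiv-i(1+6i)$ and $\varpi/\bar\varpi\equiv-(1-6i)$ modulo $9$. Integrality of $pl$ therefore forces $a_\varrho\equiv a_\varpi\pmod3$ and fixes $u$. The five values are
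$$k_3^2,\ (9+69i)^2,\ (7-45i)^2,\ -3k_3^2,\ -1360-630i.$$

For each $k_j$, three values come from $pl=0$ and from the two stated decompositions. Every other value is divisible by $3$ exactly once or has a norm that is not a perfect square. ∎

For such a prime $n$, the *block* $n$ consists of the following modes:

- the twelve *wave modes* $(\pm nk_j,0)$ and $(\pm n\bar k_j,0)$;
- the zonal modes $(\pm n(k_j-\bar k_j),b)$, where $b\in\{0,1\}$ if $r>0$ and $b=0$ if $r=0$.

Distinct blocks are disjoint. Fix blocks $n_1,\dots,n_m$ with projections $\Pi_1,\dots,\Pi_m$, and let $\Pi=\sum\Pi_i$ and $D_0=\Pi D\Pi$. Let $S_0$ be the part of $\Pi S$ made of the interactions (2.3) whose *mismatch* $\omega_{p,b}+\omega_{l,b'}-\omega_{p+l,b''}$ vanishes.

**Lemma 2.3.** *The form $S_0$ has no zonal component, and $\Pi_iS_0(u,v)=S_0(\Pi_iu,\Pi_iv)$. There is a bilinear map $\mathcal N$, with $|\mathcal N(u,v)|\le C_j\|u\|_j\|v\|_{-j}$ for all $j$, such that*
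$$\Pi S(u,v)-S_0(u,v)=\mathcal N(Ru,v)+\mathcal N(u,Rv)-R\mathcal N(u,v).$$

*Proof.* Define $\mathcal N$ by dividing each non-resonant coefficient by $i$ times its mismatch.

If the output $k=p+l$ is zonal, then (2.3) equals $-k_y\gamma_{bb'b''}$ times the mismatch. So resonant coefficients vanish and the quotients are bounded.

If the output is a wave mode, only $b=b'$ contributes. Resonances with $b=1$ are excluded by $F\notin\mathfrak F$, and those with $b=0$ stay in the block by Lemma 2.2. The coefficients are bounded. The mismatch tends to $-\omega_{k,0}\neq0$ as $|l|\to\infty$, so its nonzero values are bounded away from zero. ∎

For adapted processes $u,v$, Itô's formula now gives
$$
\begin{aligned}
\beta e^{-\beta Rt}(\Pi S-S_0)(u,v)\,dt=d\big[e^{-\beta Rt}\mathcal N(u,v)\big]-e^{-\beta Rt}\big[&\mathcal N(du-\beta Ru\,dt,v)\\&+\mathcal N(u,dv-\beta Rv\,dt)+\mathcal N(du,dv)\big].
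\end{aligned}\tag{2.7}
$$
The operator $\Pi D-D_0$ only couples $(k,1)$ to $(k,0)$ with $k_x\ne0$. These frequencies differ, so it obeys a linear version of (2.7). By *averaging* we mean using these identities and Gronwall's lemma to replace $\Pi S$ and $\Pi D$ by $S_0$ and $D_0$, with an error that carries the factor $\beta^{-1}$.

## 3 Methodology

### 3.1 Basic definitions and a small-ball estimate

Put $T=\lfloor\sqrt{\log\beta}\rfloor$. As $\beta\to\infty$ we use the following conventions.

- An event is *negligible* if its probability is $O(T^{-p})$ for every $p$.
- A *loss* is a random variable $\mathcal L\ge0$ with $\mathbb E\mathcal L=o(T)$ and $\mathbb E\mathcal L^p=O(T^p)$ for every $p$.
- $\Lambda$ denotes a quantity $\exp(C\sqrt T)$, so $\log\Lambda$ is a loss.

Both $\mathcal L$ and $\Lambda$ may change from line to line. Outside a negligible event, $\mathcal L\le T^{4/3}$ and $U\le T^{1/5}$ on $[0,T]$. The exponential in (2.5) is then at most $\Lambda$ over a unit time, and is $\beta^{o(1)}$ over $[0,T]$.

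The next lemma is in the spirit of smoothed analysis [24]. We write $s_{\min}$ for the smallest singular value.

**Lemma 3.1.** *Let $A(W)$ be a random linear map from $\mathbb R^d$ to a Hilbert space. Let $g_1,\dots,g_N$ be directions with $\sum\|g_\iota\|_{CM}\le1$, and let $\varepsilon,\theta>0$. Suppose that for each $W$ in an event $\mathcal B$ there are linear maps $A_\iota$ such that:*

1. *$s_{\min}(A(W))\le\varepsilon\theta$;*
2. *$\|A(W+\sum y_\iota g_\iota)-A(W)-\sum y_\iota A_\iota\|\le\varepsilon\theta$ for $y\in[-2,2]^N$;*
3. *$\max_\iota\operatorname{dist}(A_\iota v,E)\ge\theta$ for all unit vectors $v$ and all subspaces $E$ of dimension at most $d$. If $d=1$, only $E=\{0\}$ is required.*

*Then $\mathbb P(\mathcal B)\le C_d\sqrt{N\varepsilon}$.*

*Proof.* Let $y$ be uniform on $[-1,1]^N$. The Cameron–Martin theorem and the Cauchy–Schwarz inequality give
$$\mathbb P(\mathcal B)^2\le e\,\mathbb P\Big(W+\sum y_\iota g_\iota\in\mathcal B\Big).$$
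Fix $W$ and suppose the set $Y$ of those $y$ for which the shifted path lies in $\mathcal B$ is nonempty. Expanding at a point of $Y$ gives an affine family $\hat A(y)$ whose derivatives satisfy (3), and $s_{\min}(\hat A)\le2\varepsilon\theta$ on $Y$.

Consider the polynomial $P=\wedge^d\hat A$. It is not identically zero. Otherwise, at a point of maximal rank, every $A_\iota$ would map the kernel of $\hat A$ into its range, contradicting (3).

Let $s_1\ge\dots\ge s_d$ be the singular values of $\hat A(y)$, with right singular vectors $v_a$ and left singular vectors $u_a$. For a unit vector $u$ orthogonal to the range,
$$|\langle\partial_\iota P,u_1\wedge\dots\wedge u_{d-1}\wedge u\rangle|=s_1\cdots s_{d-1}|\langle A_\iota v_d,u\rangle|.$$
Hence $|P|\le2\varepsilon\max_\iota|\partial_\iota P|$ on $Y$. For $d=1$ this inequality is immediate.

On a coordinate line, $P$ takes values in a space of dimension at most $d+1$. For a nonzero scalar polynomial, $p'/p=\sum(y-\text{root})^{-1}$. So on almost every line in the $\iota$-th coordinate, the set $\{|P|\le2\varepsilon|\partial_\iota P|\}$ has length at most $C_d\varepsilon$. Summing over $\iota$ gives the claim. ∎

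### 3.2 Chaos in a resonant block

The averaged equation of block $n$ is
$$dx=\big(D_0x+\tfrac12S_0(x,x)+f_0\big)dt+\Pi(dW,0),\tag{3.1}$$
where $\Pi$ projects on this block and $f_0$ is the zonal part of $\Pi(f,0)$. Write $x=(a,Z)$, with wave part $a\in\mathcal W\cong\mathbb C^6$ and zonal part $Z$.

The process $Z$ is a stable Ornstein–Uhlenbeck process. It is non-degenerate because $D$ couples the top layer to the bottom one. The noise on $a$ is non-degenerate, and $S_0$ conserves $|a|^2$ by (2.3). By Girsanov's theorem, the transition probabilities are equivalent to Lebesgue measure. By Doob's theorem, they converge in total variation to a unique invariant measure $\pi$. Let $M_t$ be the derivative cocycle of (3.1) and $\lambda^{(n)}$ its top exponent.

**Proposition 3.2.** *There are $c,C>0$, depending only on $\alpha,C_\sigma,F_1,F_2,r/\nu$, such that if $\eta\ge C\eta_z$ and $\eta\ge C\nu^3n^{\alpha+6}$, then*
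$$\lambda^{(n)}\ge c\min\{(\eta n^{-\alpha})^{1/3},\ \nu n^2(\eta/\eta_z)^{1/2}\}.$$
*Moreover, for $\pi$-almost every $x$ and every $v\ne0$, almost surely $t^{-1}\log|M_tv|\to\lambda^{(n)}$.*

The use of Fisher information and of the shear produced by scaling comes from [4]. The power $1/3$ is that of [3]. The last two steps follow the scheme of [13].

*Proof.* Measure time in units of $(\nu n^2)^{-1}$ and put
$$A^2=\eta n^{-\alpha}(\nu n^2)^{-3},\qquad\varepsilon=\max\{A^{-1/3},(\eta_z/\eta)^{1/4}\}.$$
After rescaling $a$ and $Z$,
$$da=\big(AX(a)+S_0(Z,a)-\Gamma a\big)dt+\Sigma\,dB,\qquad(\mathbb E|Z|^2)^{1/2}\le CA\varepsilon^2.$$
Here $\Gamma$ and $\Sigma$ are diagonal with entries in $[c,C]$, and $S_0(Z,\cdot)$ is skew-adjoint on $\mathcal W$. The field $X(a)=\frac12S_0(a,a)$ does not depend on $n$. It acts separately on the triad $\mathcal W^+$ and on its mirror image $\mathcal W^-$, in the form
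$$\dot a_j=c_j\bar a_{j+1}\bar a_{j+2},\qquad c_j\neq0,\quad c_1+c_2+c_3=0.$$
We must show that $\lambda^{(n)}\ge c\varepsilon^{-2}-C$ in these units.

*Step 1: entropy.* Let $w$ solve $w'=-(A\nabla X(a)+S_0(Z,\cdot)-\Gamma)^{\mathsf T}w$ in $\mathcal W$. Take $Z$ stationary and $(a_0,w_0)$ an independent standard Gaussian. Given the path of $Z$, let $p_t$ be the density of $(a_t,w_t)$, and put $I_t=\mathbb E\int|\nabla_ap_t|^2/p_t$.

The drift of $(a,w)$ is divergence free. Hence the entropy $-\int p_t\log p_t$ has derivative $\frac12\int|\Sigma\nabla_ap_t|^2/p_t$. Bounding entropy by a logarithmic moment gives
$$c\int_0^tI_{t'}\,dt'\le C+\mathbb E\log(1+|a_t|+|w_t|).\tag{3.2}$$
To justify this, first cut off the drift of $a$ radially and use the corresponding equation for $w$. The cutoff is removed by lower semicontinuity of Fisher information.

The drift of $a$ alone has divergence $-\operatorname{tr}\Gamma$. The same argument and convexity bound the Fisher information of the $a$-marginal of $\pi$ by $C$. By the Sobolev inequality, its density is bounded in $L^{6/5}$. Its second moment is bounded too.

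*Step 2: shear.* The triad system is Hamiltonian and completely integrable, with compact level sets. Its integrals are $\operatorname{Im}(a_1a_2a_3)$ and $|a_1|^2/c_1-|a_j|^2/c_j$ for $j=2,3$. The regular invariant tori of $X$ fill an open set of full measure, and $\det\nabla X\not\equiv0$.

By Step 1 there is a compact set $\mathcal K$, independent of $A$ and $\varepsilon$, such that $\mathbb P(a_t\in\mathcal K)\ge0.9$ for large $t$. We choose it so that $\det\nabla X\ne0$ on $\mathcal K$ and so that finitely many action–angle charts $(\mathcal I,\vartheta)$ cover it.

In such a chart $X=(0,\Omega(\mathcal I))$. Regard $w$ as a covector with components $(w_{\mathcal I},w_\vartheta)$. Then
$$
\begin{aligned}
d\mathcal I&=O(1+|Z|)\,dt+O(1)\,dB,\\
dw&=-A\big(\Omega'(\mathcal I)^{\mathsf T}w_\vartheta,0\big)dt+O\big((1+|Z|)|w|\big)dt+O(|w|)\,dB.
\end{aligned}
$$
Let $\tau=c_0/(A\varepsilon)$ with $c_0$ small. Then $\sqrt\tau+\tau\,\mathbb E(1+|Z|)\le C\sqrt{c_0}\,\varepsilon$. Suppose $a_t\in\mathcal K$, and let $H$ be the value of $|w|+A\tau|\Omega'^{\mathsf T}w_\vartheta|$ at time $t$. Stop when $|w|=2H$ or when the chart is left.

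By Doob's and Markov's inequalities, outside an event of probability $0.1$ the $O(\cdot)$ terms change $\mathcal I$ by at most $C\sqrt{c_0}\,\varepsilon$ and $w$ by at most $C\sqrt{c_0}\,\varepsilon H$ on $[t,t+\tau]$. So $w$ stays within $C\sqrt{c_0}H$ of a motion with constant velocity. For small $c_0$ the stopping does not occur, and $|w_t|+|w_{t+\tau}|\ge H/4$.

Now put $\phi=w\cdot X(a)$. Since $\nabla X(a)a=2X(a)$,
$$d(w\cdot a)=-A\phi\,dt+w\cdot\Sigma\,dB,\qquad d\phi=O\big((1+|Z|)|w|\big)dt+O(|w|)\,dB.$$
Outside a further event of probability $0.1$, the quantity $\phi$ varies by at most $C\varepsilon H$, while $A|\int\phi\,dt|\le CH$. Hence $|\phi|\le C\varepsilon H$ on $[t,t+\tau]$. Put $\hat\phi=\phi/|w|$. For large $t$ we conclude that, at one of the times $t$ and $t+\tau$,
$$\mathbb P\big(a\in\mathcal K,\ |\hat\phi|\le C_1\varepsilon\big)\ge\tfrac14.$$

*Step 3: the exponent.* Let $\chi\ge0$ be a cutoff equal to $1$ on $\mathcal K$ and compactly supported in $\{\det\nabla X\ne0\}$. Let $\operatorname{cl}$ denote truncation to $[-1,1]$. The vector field
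$$\chi(a)\operatorname{cl}\big(\hat\phi/C_1\varepsilon\big)\,\nabla_a\hat\phi/|\nabla_a\hat\phi|^2$$
is bounded, and its divergence in $a$ is $\chi\mathbf 1_{|\hat\phi|\le C_1\varepsilon}/(C_1\varepsilon)+O(1)$. Integrating by parts against the density gives $I_t+I_{t+\tau}\ge c\varepsilon^{-2}-C$.

By (3.2), the smallest exponent of $M_t|_{\mathcal W}$ is at most $C-c\varepsilon^{-2}$. The twelve exponents on $\mathcal W$ sum to $-\operatorname{tr}\Gamma$, which proves the lower bound. Zonal perturbations decay, so $\lambda^{(n)}$ is attained on $\mathcal W$.

*Step 4: an invariant subbundle.* Let $\mathcal S$ be the random subspace of vectors growing at a rate below $\lambda^{(n)}$. The function $\sup_{|v|=1}\mathbb P_x(v\in\mathcal S)$ is subharmonic, hence constant almost everywhere. Suppose the constant is positive. By Lévy's zero-one law it equals $1$, and by upper semicontinuity the supremum is attained. Then
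$$E(x)=\{v:\mathbb P_x(v\in\mathcal S)=1\}$$
is a nonzero subspace of constant dimension. It does not contain $\mathcal W$, and $M_tE(x_0)=E(x_t)$.

Let $P(x)$ be the orthogonal projection on $E(x)$, and let $\chi$ be a test function. Since $\|P(x_t)-P(x_0)\|\le C\|M_t-1\|$,
$$\mathbb E\Big[B_t\int\big(P(x_t)-P(x_0)\big)\chi(x_0)\,dx_0\Big]=O(t^{3/2}).$$
The flow $x_0\mapsto x_t$ has constant Jacobian. After a change of variables, the left side equals $-t\int P\,\Sigma\nabla_a\chi\,dx+o(t)$. Hence $E$ depends only on $Z$. Now compare two initial values of $a$ under the same noise and differentiate at $t=0$. This gives $S_0(e,E)\subset E$ for all $e\in\mathcal W$.

*Step 5: irreducibility.* For $e=(0,0,\zeta)\in\mathcal W^+$, the map $S_0(e,\cdot)$ kills $\mathcal W^-$ and acts on $\mathcal W^+$ by
$$v\mapsto(c_1\bar\zeta\bar v_2,\ c_2\bar\zeta\bar v_1,\ 0).$$
Products of such maps give all complex multiples of the coordinate projections. So $E\cap\mathcal W$ is $0$, $\mathcal W^+$ or $\mathcal W^-$, and its dimension is constant.

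The last two cases contradict invariance under $M_t$, because $S_0(Z,\cdot)$ maps $\mathcal W^\pm$ nontrivially into $\mathcal W^\mp$ for almost every $Z$. In the first case $S_0(\mathcal W,E)=0$, so $E$ is purely baroclinic and zonal. For $r=0$ the block has no such vectors. For $r>0$ friction immediately gives them a barotropic component, contradicting invariance again. So the constant in Step 4 is zero. ∎

### 3.3 Framework for SPDEs

The following argument does not use the form of (2.2). For each $\beta$, let $J$ be an adapted, ergodic, log-integrable cocycle of compact injective operators on a Hilbert space $\mathcal H$. Let $\Pi_1,\dots,\Pi_m$ be fixed finite rank projections, and let $M^i$ be adapted invertible cocycles on their ranges.

Choose independent non-degenerate Gaussian vectors $\xi^1,\dots,\xi^d$ at the initial time, and let $V_t$ be the span of their images at time $t$. We consider time windows $[t_0,t_0+T]$ with $t_0\ge2d$. All bounds are required to be uniform in $t_0$, and we relabel the window as $[0,T]$. Write $\xi_j=J_{0,j}\xi$, and let $\mathcal F_j$ denote the past at time $j$. Let $w_i\in\operatorname{ran}\Pi_i$ be uniformly distributed unit vectors, independent of each other and of everything else.

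**Assumption B.** There are numbers $\lambda^i\ge\lambda>0$ such that the following hold.

- **B1** (no collapse). $\mathbb E\sup_{\xi\in V_0,\,\|\xi\|=1}\big(\log\|\xi_T\|\big)^2\le T^C$.
- **B2** (weak coupling). Outside a negligible event, for all $\xi\in V_0$, all $i$ and all integers $0\le j<T$,
$$|\Pi_i\xi_{j+1}-M^i_{j,j+1}\Pi_i\xi_j|\le\Lambda\beta^{-1}\|\xi_j\|.$$
- **B3** (expansion). For $I\subset\{1,\dots,m\}$ and any $\mathcal F_j$-measurable unit tensors $\Theta_j\in\bigotimes_{i\in I}\operatorname{ran}\Pi_i$, the following is a loss:
$$\max_{0\le j\le T}\Big|\log\big|\big(\textstyle\bigotimes_{I}M^i_{j,T}\big)\Theta_j\big|-(T-j)\sum_{I}\lambda^i\Big|.$$
- **B4** (regeneration). Outside a negligible event, for all $\xi\in V_0$ and all integers $0\le j<T$,
$$\max_i|\langle w_i,\Pi_i\xi_T\rangle|\ge e^{\lambda(T-j)-\mathcal L}\beta^{-1}\|\xi_j\|.$$

We first record a consequence of B3 alone. Put $w_i(j)=(M^i_{j,T})^*w_i$ and $\hat w_i(j)=w_i(j)/|w_i(j)|$. For a unit tensor $\Theta$ independent of the $w_i$, all moments of $\log|\langle\bigotimes w_i,\Theta\rangle|$ are bounded, as one sees by contracting one factor at a time. So B3 gives, for all $0\le j\le T$ and $\mathcal F_j$-measurable $\Theta_j$,
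$$\big|\log|w_i(j)|-\lambda^i(T-j)\big|\le\mathcal L,\qquad\big|\big\langle\textstyle\bigotimes_I\hat w_i(j),\Theta_j\big\rangle\big|\ge e^{-\mathcal L}|\Theta_j|.\tag{3.3}$$

**Theorem 3.3.** *Under Assumption B, $\liminf_{\beta\to\infty}\lambda_d\ge\lambda$.*

*Proof.* For unit vectors $w=(w_i)$ define a Hilbert norm by
$$|\xi|_w^2=\sum_i\langle w_i,\Pi_i\xi\rangle^2+\beta^{-2}\|\xi\|^2.$$
Pair B2 with $w_i(j+1)$, sum over $j$, and divide by $|w_i(0)|$. By (3.3),
$$|\langle\hat w_i(0),\Pi_i\xi\rangle|\le e^{\mathcal L-\lambda T}|\langle w_i,\Pi_i\xi_T\rangle|+\sum_{j<T}e^{\mathcal L-\lambda j}\beta^{-1}\|\xi_j\|.$$
Assumption B4 bounds each term of the sum, and also $\beta^{-1}\|\xi\|$. So, outside a negligible event,
$$|\xi_T|_w\ge e^{\lambda T-\mathcal L}|\xi|_{\hat w(0)}\qquad\text{for all }\xi\in V_0.\tag{3.4}$$

The norm on the right depends on the future, so (3.4) cannot be iterated directly. We pass to volumes. Let $\Xi^a_t$ be the exterior product of the images of $\xi^1,\dots,\xi^a$. Let $|\Xi|_w$ denote volume in the norm $|\cdot|_w$, and put
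$$[\Xi]=\sup_w|\Xi|_w,\qquad\Psi_t=\log[\Xi_t^d]-\log[\Xi_t^{d-1}].$$
By the Cauchy–Binet formula,
$$|\Xi^a|_w^2=\sum_{|I|\le a}\beta^{-2(a-|I|)}\|w_I\lrcorner\,\Xi^a\|^2,$$
where $w_I\lrcorner$ is contraction with the functionals $\langle w_i,\Pi_i\cdot\rangle$, $i\in I$. Each contraction is multilinear in $(w_i)_{i\in I}$. Applying (3.3) to its largest scalar component gives
$$|\Xi_0^d|_{\hat w(0)}\ge e^{-\mathcal L}[\Xi_0^d],\qquad|\Xi_T^{d-1}|_w\ge e^{-\mathcal L}[\Xi_T^{d-1}].$$
The ratio $|\Xi^d|_w/|\Xi^{d-1}|_w$ is the distance from the last vector to the span of the others. By (3.4), this distance grows by a factor at least $e^{\lambda T-\mathcal L}$. Therefore, outside a negligible event,
$$\Psi_T\ge\log\frac{|\Xi_T^d|_w}{|\Xi_T^{d-1}|_w}-\mathcal L\ge\log\frac{|\Xi_0^d|_{\hat w(0)}}{|\Xi_0^{d-1}|_{\hat w(0)}}+\lambda T-\mathcal L\ge\Psi_0+\lambda T-\mathcal L.$$

In all cases $\Psi_t=\log(\|\Xi^d_t\|/\|\Xi_t^{d-1}\|)+O(\log\beta)$. So B1 bounds $\Psi_T-\Psi_0$ by $T^C$ in $L^2$, and the negligible event contributes $o(1)$ to its mean. Thus $\mathbb E(\Psi_T-\Psi_0)\ge(\lambda-o(1))T$ in every window.

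Now fix $\beta$ and sum over consecutive windows. By B1, $\lambda_d$ is finite. The Gaussian vectors are almost surely in general position relative to the Oseledets filtration, so $\Psi_t/t\to\lambda_d$ along the window endpoints. The $L^2$ bound on the increments lets us take expectations, and $\lambda_d\ge\lambda-o(1)$. ∎

## 4 Positive Lyapunov exponents for the stochastic 2LQG model

**Theorem 4.1.** *Let $F\notin\mathfrak F$ and let the forcing be as in Section 2.2. There are $c,C>0$, depending only on $\alpha,C_\sigma,F_1,F_2,r/\nu$, with the following property. Suppose that*

1. *$\eta\ge C\eta_z$, and*
2. *$1\le d\le c(\eta/\nu^3)^{1/(4\alpha+24)}$.*

*Then there is $\beta_0$, depending on all the other parameters, such that for $\beta\ge\beta_0$ every ergodic invariant measure of (1.1) satisfies*
$$\lambda_d\ge c\min\big\{d^{-4\alpha/3}\eta^{1/3},\ \nu(\eta/\eta_z)^{1/2}\big\}.$$
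*In particular, $\lambda_d\ge cd^{-4\alpha/3}\eta^{1/3}$ if $\eta_z\le\nu^2\eta^{1/3}$.*

*Proof.* Let $m=C_0d^3$, where the absolute constant $C_0$ is fixed in the proof of B4. By the prime number theorem for progressions, there are $m$ blocks with $n_i\le Cd^4$. Proposition 3.2 applies to all of them. Put $\lambda^i=\lambda^{(n_i)}$ and $\lambda=\min_i\lambda^i$. Let $M^i$ be the solution operator of
$$v'=\big(\beta R+D_0+S_0(\Pi_iq,\cdot)\big)v.$$
The measure $\mu$ was chosen arbitrarily for each $\beta$, so by Theorem 3.3 it suffices to verify Assumption B. From now on, constants may depend on everything except $\beta$, $\mu$, the initial vectors and the window.

### Proof of B1

We show that the noise drives perturbations out of high frequencies. This mechanism was found in [14] for the Navier–Stokes equations. Here it has to reach the unforced layer, cover whole subspaces, and cost only powers of $\log\beta$.

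Let $Q_t$ be the trace of $\|\cdot\|_{1-s}^2$ relative to $\|\cdot\|_{-s}^2$ on $V_t$. It is the Dirichlet quotient of $\Xi^d_t$ in $\wedge^d\mathcal H$. The operator $R$ is skew and commutes with $\Delta$, so the usual log-convexity computation [2] gives
$$Q'\le CU^2Q,\qquad(\log\|\Xi^d\|)'=-\nu Q+O(U\sqrt Q).\tag{4.1}$$
We prove by induction on $d$ that, for $t\ge2d$ and every $p$,
$$\mathbb P\Big(\sup_{[t,t+1]}Q>K^2\Big)\le C_pK^{-p}\qquad\text{if }K\ge T^{C_d}.\tag{4.2}$$
Every vector of $V_t$ has Dirichlet quotient at most $Q_t$, so (4.2) implies B1.

*Step 1: reduction.* Let $E_t$ be the span of the first $d-1$ vectors. Given a time $t_0$, put $t_1=t_0+K^{-2}$ and $t_2=t_0+K^{\delta-2}$. Let $\mathcal B(K,t_0)$ be the event that:

- $K^2/2\le Q\le4K^2$ on $[t_0,t_2]$;
- $U^2$ and the trace quotient of $E$ are at most $K^{\delta/2}$ on $[t_0-1,t_0+1]$.

We claim that $\mathbb P(\mathcal B(K,t_0))\le Ce^{-cK^\delta}$.

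The claim implies (4.2). Indeed, discard the events $\mathcal B(K',t_0)$ for $K'=K,2K,4K,\dots$ and $t_0\in K'^{\delta-2}\mathbb Z\cap[t-1,t+1]$. By Lemma 2.1 and the induction hypothesis, we may also assume the second condition on all of $[t-2,t+2]$. On an interval of length $K^{-\delta}$, (4.1) bounds $Q$ by a non-increasing function that is at most $2Q$. This function spends time at most $2K'^{\delta-2}$ in $[K'^2,4K'^2]$. These times sum to less than $K^{-\delta}$, so $Q\le K^2$ at the end of the interval.

*Step 2: a small random vector.* Let $P$ be the orthogonal projection in $\mathcal H$ onto $E_{t_2}^\perp$. Let $\xi^\circ\in V_{t_0}$ be a unit vector orthogonal to $E_{t_0}$, and put $\Phi=PJ_{t_0,t_2}\xi^\circ$. On $\mathcal B$, (4.1) gives $\|\Phi\|\le\varepsilon:=e^{-cK^\delta}$. If $C_d$ is large, then $K$ and $\beta$ are both $\varepsilon^{-o(1)}$.

Divide $[t_1,t_2]$ into $\lceil\varepsilon^{-c_1}\rceil$ equal intervals, with $c_1=c_1(\alpha)$ small. As directions take their indicator functions times the real Fourier modes with $|p|\le\varepsilon^{-c_1}$, normalised in $\|\cdot\|_{CM}$. There are at most $\varepsilon^{-1/100}$ of them. On $\mathcal B$, the map $J_{t_0,t_2}|_E$ has bounded inverse, so the second derivatives of $\Phi$ are bounded for small shifts.

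Steps 3–5 show that, on $\mathcal B$, some first derivative of $\Phi$ exceeds $\varepsilon^{1/10}$. Apply Lemma 3.1 with $d=1$, with the directions multiplied by $\varepsilon^{1/3}$, with $\theta=\varepsilon^{13/30}$, and with $\varepsilon^{1/5}$ in place of its $\varepsilon$. This proves the claim.

*Step 3: the adjoint equation.* Suppose that, at some point of $\mathcal B$, all these first derivatives are at most $\varepsilon^{1/10}$. Call a quantity *tiny* if it is $O(\varepsilon^c)$ for some $c>0$. Write $\lesssim$ for inequalities that hold up to a factor $CK^{C'\delta}$, with $C'$ an absolute constant.

Let $\xi(t)\in V_t$ be the solution with $\xi(t_2)=K^{-s}\Phi$. Then $\|\xi(t_0)\|\asymp K^{-s}$, and $\xi$ decays by a factor $\varepsilon$ on $[t_0,t_2]$. By (4.1) for a single vector, its Dirichlet quotient at $t_1$ is comparable to $K^2$. The smoothing estimate (2.5) and interpolation give, for $|j|\le s$,
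$$\|\xi(t_1)\|_j\asymp K^j,\qquad\sup_{[t_1,t_2]}\|\xi\|_j\le CK^j.\tag{4.3}$$

Let $k$ be $\lceil K^\delta\rceil(1,0)$ or $\lceil K^\delta\rceil(1,1)$, and let $w_0$ be $e^{-ik\cdot x}$ times a unit vector of $\mathbb C^2$. With adjoints taken for $\langle\cdot,\cdot\rangle$, put
$$w(t)=J_{t,t_2}^*P^*e^{\beta R(t_2-t_1)}w_0.$$
Smoothing over a time $K^{-\delta/2}$ gives $\|e\|_s\le CK^{\delta s/2}\|e\|$ on $E_{t_2}$. So the $k$-th Fourier coefficient of a unit vector of $E_{t_2}$ is $O(K^{-2})$, and $P^*$ changes its argument by $O(K^{-2})$ in $H^s$. Hence
$$\|w\|_{10}\lesssim1,\qquad\|w(t_1)-w_0\|_8\lesssim K^{-2}.\tag{4.4}$$

Define
$$\varphi_t(u)=\langle w(t),S(u,\xi(t))\rangle,\qquad\langle\rho(t),u\rangle=\int_t^{t_2}\varphi_{t'}(J_{t,t'}u)\,dt'.$$
Then $\langle\rho,u\rangle'=-\langle\rho,Lu\rangle-\varphi(u)$.

We need the explicit form of $S$. For the top-layer field $(e^{ip\cdot x},0)$ and $l=k-p$, the $k$-th Fourier coefficient of $S(\cdot,\xi)$ is
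$$\mathsf s_k(l)=(k\times l)\Big(\big(G_{11}(l)-G_{11}(p)\big)\xi_1(l)+G_{12}(l)\xi_2(l),\ -G_{21}(p)\xi_2(l)\Big).\tag{4.5}$$
By (2.1), $|\mathsf s_k(l)|\le C|k|^4(|l|^{-2}|\xi_1(l)|+|l|^{-3}|\xi_2(l)|)$ for all $k$ and $l$. So, for every top-layer field $e$,
$$|\langle w,S(e,\xi)\rangle|\le C\|w\|_6\|e\|_0N(\xi),\qquad N(\xi):=\|\xi_1\|_{-2}+\|\xi_2\|_{-3}.\tag{4.6}$$
The same holds with the layers exchanged. Therefore $|\varphi(u)|\lesssim K^{-2}\|u\|_0$ and $\|\rho\|_0\lesssim K^{-4}$ on $[t_1,t_2]$.

The operator $PJ_{t_0,t_2}$ vanishes on $E_{t_0}$ for every noise path. So, by (2.6), the derivative of $K^{-s}\langle e^{\beta R(t_2-t_1)}w_0,\Phi\rangle$ in a direction $g$ is $\int\langle\rho,(g,0)\rangle dt$, up to a tiny error. Now use the lower bound in (2.4), the bound on $\|\rho\|_0$, and $\|\rho'\|_{-2}\le\varepsilon^{-o(1)}$. They show that the top-layer component $\rho_1$ is tiny in $H^{-2}$, uniformly on $[t_1,t_2]$.

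*Step 4: eliminating the bottom layer.* Let $e$ be a top-layer field with $\|e\|_0=1$ and frequencies in $[K^{1-\delta}/2,2K^{1+\delta}]$. Let $P_2$ be the projection on the bottom layer, and let $L_{ij}$ be the entries of the multiplier $\beta R+D$. Then
$$\tilde e:=P_2Le=(0,L_{21}e+He),\qquad He=J(G_{21}e,q_2).$$
The operator $H$ has order $-3$, and
$$L_{21}(p)=O(1+\beta|p|^{-3}),\qquad L_{22}(p)=-\nu|p|^2+O(1+\beta/|p|).$$

Put $y(e)=\langle\rho,\tilde e\rangle+\varphi(e)$. Since $\rho_1$ is tiny, so is the integral of $y(e)$ over any subinterval of $[t_1,t_2]$. The component $q_2$ carries no noise, so $y(e)$ is $C^{1,1/3}$ in time with norm $\varepsilon^{-o(1)}$. By interpolation, $y(e)$ and $y(e)'$ are tiny. The same is true of $y(L_{22}e)$, where $L_{22}e$ is regarded as a top-layer field.

In the sum $y(e)'+y(L_{22}e)$, the terms containing $L_{21}L_{22}e$ cancel. What remains is
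$$\varphi(e)'+\varphi(L_{22}e)=\varphi(\tilde e)-\big\langle\rho,\ (0,H'e+[H,L_{22}]e)-P_2S(q,\tilde e)\big\rangle+\text{tiny}.$$
Here $\|\tilde e\|_0\lesssim1+\beta K^{-3}$, and the field paired with $\rho$ has norm $\lesssim K+\beta K^{-2}$. Thus
$$|\varphi(e)'+\varphi(L_{22}e)|\lesssim(K^2+\beta)K^{-4}.\tag{4.7}$$

*Step 5: contradiction.* At time $t_1$, let $\xi^\sharp$ be the part of $\xi$ with $K^{1-\delta}\le|l|\le K^{1+\delta}$. By (4.3) and the choice of $s$, we have $\|\xi-\xi^\sharp\|_j\le CK^{j-4}$ for $|j|\le4$, and $N(\xi^\sharp)\ge cK^{-3}$.

The transport part of $L$ is diagonal in the layers, and the off-diagonal part of $R$ has order $-3$. Together with (4.4), this gives
$$N\big((L-\nu\Delta)\xi^\sharp\big)\lesssim(K+\beta/K)N(\xi^\sharp),\qquad\|w'-\beta Rw_0\|_6\lesssim1+\beta K^{-2}.$$
By (4.6), up to an error $\lesssim K^{-1}(K^2+\beta)N(\xi^\sharp)$, the expression on the left of (4.7) equals
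$$\big\langle w_0,\ -\beta RS(e,\xi^\sharp)+\nu S(\Delta e,\xi^\sharp)+\nu S(e,\Delta\xi^\sharp)\big\rangle.$$
Take the supremum over $e$ and $w_0$. With $l$ ranging over the frequencies of $\xi^\sharp$, we obtain
$$\Big(\sum_l\big|\big(\beta R(k)+\nu(|k-l|^2+|l|^2)\big)\mathsf s_k(l)\big|^2\Big)^{1/2}\lesssim K^{-1}(K^2+\beta)N(\xi^\sharp).$$
The matrix $R(k)$ is skew-Hermitian, with eigenvalues of modulus $\gtrsim1$. Hence $\|\mathsf s_k\|_{\ell^2}\lesssim K^{-1}N(\xi^\sharp)$.

On the other hand, the second components in (4.5), for the two choices of $k$, control $|l|^{-3}|\xi_2(l)|$. In the first components,
$$G_{11}(l)-G_{11}(p)=-2(k\cdot l)|l|^{-4}+O(|k|^2|l|^{-4}),$$
and $(k\times l)(k\cdot l)$ is proportional to $l_xl_y$ for one choice and to $l_y^2-l_x^2$ for the other. So they then control $|l|^{-2}|\xi_1(l)|$.

We conclude that $N(\xi^\sharp)\lesssim K^{-1}N(\xi^\sharp)$. For a small absolute $\delta$ and large $K$ this is false. This proves (4.2).

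### Proof of B2

Apply averaging on $[j,j+1]$ to the pair $(q,\xi)$, with $\xi$ running through an $\mathcal F_j$-measurable orthonormal basis of $V_j$. Neither $dq-\beta Rq\,dt$ nor $\xi'-\beta R\xi$ contains $\beta$. Stop when $U$ exceeds $T^{1/5}$. By (2.5), the boundary and drift terms in (2.7) are at most $\Lambda$. By Doob's inequality, so is the stochastic integral, outside a negligible event. Gronwall's lemma for $e^{-\beta Rt}\Pi\xi$ gives B2.

### Proof of B3

Apply averaging to the pair $(q,q)$. It shows that $e^{-\beta Rt}\Pi q(t)$ solves the $m$ equations (3.1), up to an error that tends to zero in probability on bounded time intervals. The driving noise $\int e^{-\beta Rt}\Pi(dW,0)$ has the law of $\Pi(W,0)$, and it is independent across blocks.

The limiting semigroup commutes with the rotations $e^{Rt}$, and it carries every initial law to the product measure $\pi$. By stationarity and Lemma 2.1, the law of $\Pi q$ therefore converges to $\pi$. Also $e^{-\beta Rt}M^i_{0,t}-M_t^i\to0$ in probability, where $M^i_t$ is the derivative cocycle of (3.1) started at $\Pi_iq(0)$.

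Write $\lambda_I=\sum_I\lambda^i$. The slow space of $\bigotimes_IM_t^i$ is the kernel of the tensor product of the quotient maps by the individual slow spaces. Apply these independent maps one at a time and use Proposition 3.2. For almost every $x$, a fixed nonzero tensor then lies in this kernel with probability zero. By compactness of the unit sphere,
$$t^{-1}\log\big|\big(\textstyle\bigotimes_I M^i_t\big)\Theta\big|\to\lambda_I$$
in probability, uniformly over unit tensors $\Theta$.

All the logarithms involved are bounded by $C\int(1+|x|)\,dt$, which gives uniform integrability. So for each $\varepsilon>0$ there is an integer $T_0$ such that, for large $\beta$,
$$\int\mathsf d\,d\mu\le\varepsilon T_0,\qquad\mathsf d(q):=\sup_{|\Theta|=1}\mathbb E_q\Big|\log\big|\big(\textstyle\bigotimes_IM^i_{0,T_0}\big)\Theta\big|-\lambda_IT_0\Big|.$$

Cut $[j,T]$ at the multiples of $T_0$. The quantity in B3 is at most the sum of three terms:

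- $\sum_{aT_0\le T}\mathsf d(q(aT_0))$, whose mean is at most $\varepsilon(T+T_0)$;
- $CT_0U$, from the two incomplete steps;
- the maximum over $j$ of martingale sums, each of size $O(\sqrt T)$ in every $L^p$.

As $\varepsilon$ is arbitrary, the quantity has mean $o(T)$. Its higher moments are controlled by Lemma 2.1, so it is a loss.

### Proof of B4

Fix $j$ and an $\mathcal F_j$-measurable orthonormal basis of $V_j$. We apply Lemma 3.1 to
$$A:V_j\to\mathbb R^m,\qquad A\xi=\big(\langle w_i,\Pi_iJ_{j,T}\xi\rangle\big)_i.$$
We discard negligible events without further mention. By (4.2) and the Cauchy–Binet formula, there are $\mathcal F_j$-measurable wavevectors $l_1,\dots,l_d$ of length at most $T^C$ with the following property: every unit vector of $V_j$ has a Fourier coefficient of size at least $T^{-C}$ at one of them.

*Step 1: the directions.* Fix $\chi\in C_c^\infty(0,1)$ with integral $1$. Let $\tau=e^{-a}$, with $a$ an integer in $[1,T^{3/2}]$. Take $k=n_i(1,\pm11)$ and a mode $(l,b)$ with $|l|\le T^C$ and $l_x\neq k_x$. Put
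$$p=k-l,\qquad\Omega=\omega_{k,0}-\omega_{l,b},\qquad\zeta=\chi\big(\tfrac{t-j}\tau\big)e^{i(p\cdot x+\beta\Omega(t-j))}.$$
Write $(1,0)=\epsilon_0v_0+\epsilon_1v_1$, where both coefficients are nonzero, and let $\partial_{b'}=\beta^{-1}\partial_t-i\omega_{p,b'}$. Then
$$g=\beta\,\partial_0\partial_1\zeta,\qquad u^0=\epsilon_0(\partial_1\zeta)v_0+\epsilon_1(\partial_0\zeta)v_1$$
satisfy $\partial_tu^0=\beta Ru^0+(g,0)$, and $u^0$ vanishes outside $[j,j+\tau]$. The real and imaginary parts of $g$ are the *main directions* of block $i$.

For every wave mode $(k',0)$ of every block we also use, as *correcting directions*, the real and imaginary parts of
$$\tau^{-1}\chi\big(\tfrac{t-j}\tau\big)e^{i(k'\cdot x+\beta\omega_{k',0}(t-j))}.$$
Altogether this is a deterministic family of at most $T^C$ directions, each with $\|g\|_{CM}\le\Lambda\beta$.

For a main direction, $u-u^0$ solves the linearised equation with source $(L-\beta R)u^0$, which contains no factor $\beta$. For a correcting direction, the forcing has bounded time integral. So every response $u$ is $\beta^{o(1)}$ in $H^{s+10}$ on $[j,T]$. By a continuity argument, this persists after shifts with coefficients at most $\beta^{-1/2}$. For such shifts, the second derivatives of $A$ are $\beta^{o(1)}$.

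*Step 2: the effect of a main direction.* Say that the direction *hits* a block mode $(k',b'')$ if
$$\Omega+\omega_{k'-p,b'}=\omega_{k',b''}\quad\text{for some }b'.\tag{4.8}$$
When the two sides of (4.8) differ, they differ by at least $T^{-C}$. Indeed, if $k'\notin\{k,\bar k\}$, the difference has a nonzero limit as $|l|\to\infty$. Otherwise it equals $l_x(\kappa_{k'-p,b'}^{-1}-\kappa_{l,b}^{-1})$, and the two values of $\kappa$ differ by an element of $\mathbb Z+\{0,\pm F\}$.

Let $\xi\in V_j$ be a unit vector. On $[j,j+\tau]$, the fields $u-u^0$, $\dot\xi$ and $\xi(t)-e^{\beta R(t-j)}\xi$ are $O(\Lambda\tau)$, in $H^{s+9}$, $H^{-s-1}$ and $H^{-s-2}$ respectively. Insert this into (2.6) and integrate the oscillating terms by parts. We find
$$\Pi\dot\xi(j+\tau)=\tau e^{\beta R\tau}Y_g\xi+O(\Lambda\tau^2).\tag{4.9}$$
The linear map $Y_g$ collects the terms of $\Pi S(u^0,\xi)$ that satisfy (4.8). It is independent of $\tau$, has norm at most $T^C$, and has no component on modes that are not hit. For the complex direction, its $(k,0)$ component is
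$$i(k\times l)(|p|^2-|l|^2)\sum_{b':\ \omega_{l,b'}=\omega_{l,b}}\frac{\epsilon_{b'}(\Omega-\omega_{p,1-b'})}{\kappa_{p,b'}\kappa_{l,b'}}\,\xi_{l,b'}.\tag{4.10}$$

The perturbation $u$ of $q$ survives after time $j+\tau$, and we must remove its influence. Assume that $\Lambda\tau$ is small. The correcting directions produce wave parts of $\Pi u(j+\tau)$ that form a uniformly well-conditioned basis. Adding to $g$ a combination of them, with coefficients $O(\Lambda\tau)$, we obtain $\tilde g$ for which this wave part vanishes. Formula (4.9) is unchanged. The coefficients are random, which is harmless: we estimate each deterministic direction separately and then use linearity.

Now consider a block $i'$ none of whose zonal modes is hit. The zonal part of $\Pi_{i'}u(j+\tau)$ is $O(\beta^{-1/4})$. For the source $S(q,u^0)$, this follows from the failure of (4.8) and the Hölder bound in $U$. For $S(q,u-u^0)$ and for the correcting directions, it follows by averaging, since $S_0$ has no zonal component.

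On $[j+\tau,T]$, apply averaging to the pairs $(q,u)$, $(q,\dot\xi)$ and $(u,\xi)$. For $\tilde g$, the field $\Pi_{i'}u$ stays $O(\beta^{-1/4+o(1)})$, and
$$\Pi_{i'}\dot\xi(T)=M^{i'}_{j+\tau,T}\Pi_{i'}\dot\xi(j+\tau)+O(\beta^{-1/5}).$$
Both $\tau$ and $|w_{i'}(j)|$ are $\beta^{o(1)}$, so (4.9) yields
$$(\partial_{\tilde g}A\,\xi)_{i'}=\tau|w_{i'}(j)|\Big(\langle\hat w_{i'}(j),\Pi_{i'}Y_g\xi\rangle+O(\Lambda\tau)\Big).\tag{4.11}$$

*Step 3: choosing blocks that do not interfere.* From now on we use only main directions with $l\in\{l_1,\dots,l_d\}$. Discard block $i$ if, for one of these $l$ and one choice of the sign and of $b$, one of the following occurs: $p_x=0$, or $|p|=|l|$, or a zonal mode of block $i$ is hit. Each of these is a nontrivial polynomial equation of degree at most three in $n_i$. In the last case it is nontrivial because only $\omega_{k,0}$ has a pole at $n_i=0$. So at most $C'd$ blocks are discarded, with $C'$ absolute.

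For each remaining block $i$ and each unit vector $\xi\in V_j$, some main direction of that block satisfies
$$|\Pi_iY_g\xi|\ge T^{-C}.\tag{4.12}$$
To see this, choose $l$ at which $\xi$ has a coefficient of size at least $T^{-C}$.

- If $l$ is not zonal, choose the sign so that $k\times l\ne0$. The sum (4.10) has the single term $b'=b$. Its factor $\Omega-\omega_{p,1-b}$ is nonzero because $F\notin\mathfrak F$. It is bounded away from zero because it tends to $\omega_{k,0}$ as $|l|\to\infty$.
- If $l$ is zonal, (4.10) is a multiple, by a factor of modulus at least $T^{-C}$, of
$$(y_\pm+F)\,\epsilon_0\,\xi_{l,0}/\kappa_{l,0}+y_\pm\,\epsilon_1\,\xi_{l,1}/\kappa_{l,1},\qquad y_\pm=l_y^2\mp22n_il_y.$$
These two functionals are independent, since $(y_++F)y_--(y_-+F)y_+=44Fn_il_y$.

Next, each direction hits at most $40$ blocks. Indeed, all block wavevectors lie on seven lines through the origin. On each of the six non-zonal lines, (4.8) has at most three solutions for each $b'$, again because of the pole at the origin. On the zonal line it has at most two, because $p_x\ne0$.

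So the directions of one block hit at most $160d$ blocks. If $C_0$ is large, Turán's theorem provides $d(d+1)$ remaining blocks none of which hits another. Split them into $d+1$ groups of $d$ blocks. All these choices are $\mathcal F_j$-measurable.

*Step 4: non-degeneracy.* Consider a group $i_1,\dots,i_d$. Choose successively a direction $g_a$ of block $i_a$ and a unit vector $z_a\in\operatorname{ran}\Pi_{i_a}$, applying (4.12) each time to a vector annihilated by the previous functionals. The functionals $\langle z_a,\Pi_{i_a}Y_{g_a}\cdot\rangle$ on $V_j$ then have determinant at least $T^{-C}$ in modulus.

This determinant is multilinear in $(z_a)$, so it defines an $\mathcal F_j$-measurable tensor of norm at least $T^{-C}$. By (3.3), its modulus is at least $e^{-\mathcal L}$ when $z_a=\hat w_{i_a}(j)$, with one loss for all $j$. Consequently, for every unit vector $\xi\in V_j$, each group contains a block $i$ and a direction $g$ of that block with
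$$|\langle\hat w_i(j),\Pi_iY_g\xi\rangle|\ge e^{-\mathcal L}.$$

Choose $\tau$ comparable to $e^{-\mathcal L}\Lambda^{-2}$. This is possible because $\mathcal L\le T^{4/3}$. Restrict the $d+1$ vectors $\partial_{\tilde g}A\,\xi$ to the corresponding $d+1$ coordinates, and divide row $i$ by $\tau|w_i(j)|$. By (4.11), the resulting matrix is diagonal up to $O(\Lambda\tau)$, with diagonal entries of modulus at least $e^{-\mathcal L}$.

By (3.3), the smallest singular value of these $d+1$ vectors is therefore at least $e^{\lambda(T-j)-\mathcal L}$. They cannot all be close to a subspace of dimension $d$. Each $\tilde g$ is a bounded combination of our directions, so condition (3) of Lemma 3.1 holds with $\theta=e^{\lambda(T-j)-\mathcal L}$.

*Step 5: conclusion.* Divide all directions by $\Lambda\beta$, so that their norms sum to at most one. This divides $\theta$ by $\Lambda\beta$. By Step 1, the error in condition (2) is $\beta^{-2+o(1)}$.

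Apply Lemma 3.1 with $\varepsilon=e^{-\sqrt T}$, for each $j$ and for each of the $O(T^2)$ values $\theta\in e^{\mathbb Z}\cap[\beta^{-3/2},1]$. Outside a negligible event,
$$s_{\min}(A)\ge e^{\lambda(T-j)-\mathcal L}\beta^{-1}\qquad\text{for all }0\le j<T.$$
This is B4, and Theorem 4.1 is proved. ∎

**Remark 4.2** (Fixed $\beta$). The substitution $q(t)\mapsto\epsilon q(\epsilon t)$ multiplies $\beta,\nu,r$ and the exponents by $\epsilon$, $f$ by $\epsilon^2$, and $\eta,\eta_z$ by $\epsilon^3$. The hypotheses of Theorem 4.1 are unchanged by it. So for any given $\beta>0$ and any $d$, the model has at least $d$ positive exponents for suitably weak dissipation and forcing.

**Remark 4.3** (One layer). Theorem 4.1 also holds for the Navier–Stokes equations on the β-plane,
$$dq+J(\psi,q+\beta y)\,dt=(\nu\Delta q-rq+f)\,dt+dW,\qquad q=\Delta\psi.$$
One deletes the baroclinic modes throughout, and there is no exceptional set. In B1, Step 4 is unnecessary: $\varphi(e)$ itself is tiny, which contradicts the lower bound on $\mathsf s_k$ in Step 5. In B4 one takes $u^0=\zeta$ and $g=\beta\partial_0\zeta$, and (4.10) becomes $(k\times l)(|l|^{-2}-|p|^{-2})\xi_l$. The coupling argument of [8] is unaffected by the skew term $\beta R$. So this equation is exponentially mixing and at the same time has arbitrarily many positive exponents.

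Some questions remain open. The weakness of the zonal forcing is used only in Proposition 3.2, where it keeps each block close to an integrable system, and we expect it to be unnecessary. The threshold $\beta_0$ is not quantified, and the method does not reach $\beta=0$. Finally, the power $1/(4\alpha+24)$ comes from the multiples of a single triad. It is far below what the known upper bounds allow, and the true growth rate of the number of positive exponents is unknown.
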